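\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Packing distinct multiples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(n,m)$ be the least $h$ such that the interval $(m,m+h]$ contains distinct integers $a_1,\ldots,a_n$ with $d\mid a_d$ for every $d$, and let $f(n)=f(n,n)$. In 1980 Erd\H{o}s and Pomerance determined $f(n)$ up to a factor of order $\sqrt{\ln\ln n}$, and Erd\H{o}s later offered a prize for an asymptotic formula. We solve this problem by showing that $f(n)=(\sqrt2/e+o(1))\,n\sqrt{\ln n}$. More generally, we prove that $f(n,m)=(\sqrt2/e+o(1))\sqrt{mn\ln n}$ whenever both $m/n$ and $n/m$ are $o(\ln n)$.
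\end{abstract}

\maketitle

\section{Introduction}

Consider the arithmetic progressions $D_d=\{d,2d,3d,\ldots\}$ with differences $d$ in the set $[n]=\{1,\ldots,n\}$. We wish to pick one term from each of them, never using the same integer twice, so that all chosen terms lie in a short interval. Formally, a finite set $S\subseteq\mathbb N$ can be \emph{matched} into an interval $I$ if there are integers $a_d$, $d\in S$, such that:
\begin{enumerate}
\item[(1)] $a_d\in D_d\cap I$ for every $d\in S$,
\item[(2)] $a_d\ne a_{d'}$ whenever $d\ne d'$.
\end{enumerate}

Let $f(n,m)$ be the least integer $h$ for which $[n]$ can be matched into $(m,m+h]$, and put $f(n)=f(n,n)$. Erd\H{o}s and Pomerance \cite{EP} introduced these quantities and proved that
\begin{equation}\label{eEP}
\left(\frac{2}{\sqrt e}+o(1)\right)n\sqrt{\frac{\ln n}{\ln\ln n}}\le f(n)\le(1.7398\ldots+o(1))\,n\sqrt{\ln n}.
\end{equation}
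(They write $f(n)$ for $n+f(n,n)$, which makes no difference asymptotically.) Erd\H{o}s \cite{Er} offered a prize for an asymptotic formula, and the question appears as Problem 710 in Bloom's collection \cite{Bl}. Our main result answers it.

\begin{theorem}\label{t1}
The function $f(n)$ is asymptotic to $\frac{\sqrt2}{e}\,n\sqrt{\ln n}$. More precisely, for some absolute constant $c>0$,
$$f(n)=\left(\frac{\sqrt2}{e}+O\!\left(e^{-c\sqrt{\ln\ln n}}\right)\right)n\sqrt{\ln n}.$$
\end{theorem}

Here $\sqrt2/e=0.5202\ldots$, so neither bound in \eqref{eEP} is sharp. The lower bound remains valid if we only have to match the integers with no prime factor above $2\ln n$ (see Proposition \ref{pL}).

Our second result allows the interval to start elsewhere.

\begin{theorem}\label{t2}
There is an absolute constant $c>0$ such that, uniformly for $1\le m\le n\ln n$,
$$f(n,m)=\left(\frac{\sqrt2}{e}+O\!\left(e^{-c\sqrt{\ln\ln n}}\right)\right)\sqrt{mn\ln n}+O(m+n).$$
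In particular, $f(n,m)\sim\frac{\sqrt2}{e}\sqrt{mn\ln n}$ if both $m/n$ and $n/m$ are $o(\ln n)$.
\end{theorem}

The plan of the upper bound resembles that in the work of Alon, D\k{e}bski, Grytczuk and Przyby\l{}o \cite{ADGP} on packing shifted initial segments of the progressions $D_d$. They attach a prime to each difference that matters, reserve a subinterval for each prime or block of primes, arrange the subintervals by the size of the primes, and add up the lengths using the Prime Number Theorem. Our scheme works on a logarithmic scale, the prime attached to $d$ being the multiplier $a_d/d$. Here the lengths of the subintervals depend on the factorization of the integer being placed. Every integer thus has its own layout. The layouts of $d$ and $dp$ agree below the block containing $p$, and this suffices to control collisions. We also use two devices from \cite{EP}: Hall's theorem with prime multipliers, and a common multiplier for all large $d$ (see also \cite[Lemma 2]{vD}).

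The lower bound in \eqref{eEP} was obtained by counting smooth numbers on the two sides of a matching. Kominers \cite{Ko} recently re-examined this argument and observed that the loss of $\sqrt{\ln\ln n}$ appears to be inherent in it. We avoid the loss by replacing the indicator function of the smooth numbers with a completely multiplicative weight that decreases gradually along the primes, and by weighting each integer also according to its size.

As far as we know, the bounds \eqref{eEP} had not been improved. Recent work has concentrated on the worst starting point $m$. Van Doorn \cite{vD} confirmed the conjecture from \cite{EP} that $\max_m f(n,m)-f(n)\to\infty$. Kominers \cite{Ko} found $m$ of order $n\ln n$ with $f(n,m)=\Omega(n\ln n)$, and Chen and Korsky \cite{CK} proved that
$$n\exp\left(\left(\frac{\ln2}{2}-o(1)\right)\frac{\ln n}{\ln\ln n}\right)\le\max_m f(n,m)\le n^{4/3+o(1)}.$$

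Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{s2} and \ref{s3}, respectively. Section \ref{s4} collects a few remarks and a conjecture.

All implied constants are absolute, and $n$ is always taken to be large enough. The letter $p$ stands for a prime, $v_p(a)$ is the exponent of $p$ in $a$, and $x_+=\max\{x,0\}$. A positive integer with no prime factor above $y$ is called \emph{$y$-smooth}.

\section{Bounds for $f(n)$; Proof of Theorem \ref{t1}}\label{s2}

\subsection{Preliminaries}
It is convenient to work with the right endpoint
$$g(n,m)=m+f(n,m).$$
We allow $m>n$ from the start, as this costs no extra effort.

We need the Prime Number Theorem with its classical error term, see \cite[Theorem 6.9]{MV}. As usual, $\vartheta(x)=\sum_{p\le x}\ln p$.

\begin{lemma}\label{lP}
There is a constant $c_0>0$ such that $\vartheta(x)=x+O\big(xe^{-c_0\sqrt{\ln x}}\big)$ for all $x\ge2$.
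\end{lemma}

Put
$$L=\ln n,\qquad \eps=\exp\left(-\frac{c_0}{10}\sqrt{\ln L}\right).$$
The proofs of Propositions \ref{pL} and \ref{pU} below use only the following properties of $\eps$, the last of which is a consequence of Lemma \ref{lP}:
\begin{equation}\label{eP}
\eps=o(1),\qquad \eps\ge L^{-1/20},\qquad |\vartheta(x)-x|\le\eps^4x\quad\text{for all }x\ge\sqrt L.
\end{equation}

Matchings will be obtained from the standard fractional form of Hall's theorem.

\begin{lemma}\label{lH}
Let $S\subseteq\mathbb N$ be finite and let $I$ be a bounded interval. Suppose that for each $d\in S$ there is a probability distribution $\mu_d$ on $D_d\cap I$, and that $\sum_{d\in S}\mu_d(a)\le1$ for every integer $a$. Then $S$ can be matched into $I$.
\end{lemma}
\begin{proof}
For $S'\subseteq S$ let $U=\bigcup_{d\in S'}(D_d\cap I)$. Then $|S'|=\sum_{a\in U}\sum_{d\in S'}\mu_d(a)\le|U|$. By Hall's theorem \cite{Ha}, the sets $D_d\cap I$ have distinct representatives.
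\end{proof}

Finally, we record three elementary inequalities. For $u\ge0$ let $\psi(u)=\frac{1-u}{1+u}$. This function is decreasing and satisfies $\psi(u)\ge1-2u$.

\begin{lemma}\label{lE}
Let $u,u',v\ge0$ and $q,r>0$. Then
\begin{enumerate}
\item[(i)] $\psi(u)\psi(u')\ge\psi(u+u')$,
\item[(ii)] $(1+r)\,\psi\big(\sqrt{qr}\,e^{(q-r)/2}\big)\ge1-q$,
\item[(iii)] $\dfrac{v}{1+2v}\le r^2v+\dfrac12(1-r)_+^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the identity $\psi(u)\psi(u')=\psi\big(\frac{u+u'}{1+uu'}\big)$.

For (ii), put $t=(q-r)/2$ and $w=\sqrt{qr}\,e^t$. Since $(1-t)e^t\le1$, we have
$$(1+r)(1-w)-(1-q)(1+w)=q+r-2\sqrt{qr}\,(1-t)e^t\ge q+r-2\sqrt{qr}\ge0.$$

Part (iii) is clear for $r\ge1$. For $r<1$, the right-hand side exceeds the left-hand side by $\frac{(r(1+2v)-1)^2}{2(1+2v)}$.
\end{proof}

\subsection{The lower bound in Theorem \ref{t1}}
We prove the following stronger statement.

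\begin{proposition}\label{pL}
Let $m\ge n$, and suppose that the set of $2L$-smooth integers in $[n]$ can be matched into $(m,M]$. Then
$$M\ge\left(\frac1e-O(\eps)\right)\sqrt{2mnL}.$$
\end{proposition}

Put $y=2(1-\eps)L$ and $u_p=(\sqrt p-1)/\sqrt y$. Let $W$ be the completely multiplicative function given by
$$W(2)=1,\qquad W(p)=\psi(u_p)\ \text{ for }3\le p\le y,\qquad W(p)=0\ \text{ for }p>y.$$
We claim that
\begin{equation}\label{eW}
W(j)\ge\psi\big(\sqrt{j/y}\big)\qquad\text{for every }j\in\mathbb N.
\end{equation}
This is clear for $j\ge y$. If $j<y$ and $p_1,\ldots,p_k$ are the odd prime factors of $j$, listed with multiplicity, then $\sum_i(\sqrt{p_i}-1)\le\prod_i\sqrt{p_i}\le\sqrt j$. Hence \eqref{eW} follows by repeated use of Lemma \ref{lE}(i).

Since $W(p)<1$ for odd $p$, the sum
$$Z=\sum_{b\text{ odd}}W(b)=\prod_{3\le p\le y}(1-W(p))^{-1}$$
is finite. The next lemma compares the weight $W$, from $n/y$ onwards, with the measure $dx/x$. Its proof uses a random smooth number with independent exponents, a model familiar from the saddle-point method (cf. \cite{HT}).

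\begin{lemma}\label{lD}
Let $M\ge n$, and let $F:(0,\infty)\to\mathbb R$ be a function of total variation at most $6$ that vanishes outside $[M/y,M]$. Then
$$\int_0^\infty F(x)\,\frac{dx}{x}\le\frac{\ln2}{Z}\sum_{a\ge1}F(a)W(a)+O(\eps).$$
\end{lemma}
\begin{proof}
Let $\mathbf b$ be a random odd integer taking the value $b$ with probability $W(b)/Z$. The exponents $v_p(\mathbf b)$, $3\le p\le y$, are independent geometric random variables with mean $(1-u_p)/(2u_p)$ and variance $(1-u_p^2)/(4u_p^2)$. By partial summation, using \eqref{eP} above $\sqrt L$ and $\vartheta(x)=O(x)$ below it,
$$\sum_{3\le p\le y}\frac{\ln p}{\sqrt p-1}=\sum_{p\le y}\frac{\ln p}{\sqrt p}+O(\ln y)=2\sqrt y+O\big(\eps^4\sqrt y+L^{1/4}\big)=\big(2+O(\eps^4)\big)\sqrt y.$$
Therefore
$$\E\ln\mathbf b=\frac12\sum_{3\le p\le y}\left(\frac{\sqrt y}{\sqrt p-1}-1\right)\ln p=\big(1+O(\eps^4)\big)\frac y2=\big(1-\eps+O(\eps^4)\big)L,$$
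while
$$\operatorname{Var}(\ln\mathbf b)=O\Big(y\sum_{p\le y}\frac{(\ln p)^2}{p}\Big)=O\big(L(\ln L)^2\big).$$
In particular, $\ln(n/y)-\E\ln\mathbf b\ge\eps L/2$, and Chebyshev's inequality gives
\begin{equation}\label{eC}
\Pr(\mathbf b>n/y)=O\left(\frac{(\ln L)^2}{\eps^2L}\right).
\end{equation}

Let $G(x)=\sum_{k\in\mathbb Z}F(2^kx)$. This sum has $O(\ln L)$ nonzero terms, each of size $O(1)$. If $x\le n/y$, then all its terms with $k<0$ vanish. As $W(2)=1$, we deduce from \eqref{eC} and \eqref{eP} that
\begin{equation}\label{eG}
\frac1Z\sum_{a\ge1}F(a)W(a)=\E\sum_{k\ge0}F(2^k\mathbf b)=\E\,G(\mathbf b)+O(\eps).
\end{equation}

Note that $G(2x)=G(x)$. Moreover, on any interval $[x,2x]$ the function $G$ has variation at most $6$, and its integral against $dt/t$ equals $\int_0^\infty F(t)\,dt/t$. In particular, $G_0=G-\inf G$ takes values in $[0,6]$.

Put $H=\lceil1/\eps\rceil$ and consider an integer $j\in[H,2H)$ with odd part $j'$. By \eqref{eW}, we have $W(j')=W(j)\ge1-2\sqrt{2H/y}\ge1-\eps$. Keeping only the values of $\mathbf b$ divisible by $j'$, we get
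$$\E\,G_0(\mathbf b)\ge\sum_{b\text{ odd}}\frac{W(j'b)}{Z}\,G_0(j'b)=W(j)\,\E\,G_0(j\mathbf b)\ge\E\,G_0(j\mathbf b)-6\eps.$$
Thus $\E\,G(\mathbf b)\ge\E\,G(j\mathbf b)-6\eps$. On the other hand, comparing a Riemann sum with the integral over $[Hb,2Hb]$ shows that, for every $b$,
$$\left|\sum_{j=H}^{2H-1}G(jb)\ln\frac{j+1}{j}-\int_0^\infty F(x)\,\frac{dx}{x}\right|\le\frac6H\le6\eps.$$
The coefficients $\ln\frac{j+1}{j}$ add up to $\ln2$, so
$$\ln2\cdot\E\,G(\mathbf b)\ge\int_0^\infty F(x)\,\frac{dx}{x}-12\eps.$$
Together with \eqref{eG}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pL}]
Clearly $M>m\ge n$. Define $q(x)>0$ for $x>0$, and $r(x)\in(0,1]$ for $0<x\le M$, by the equations
\begin{equation}\label{eqr}
q(x)e^{q(x)-1}=\frac{M}{xy},\qquad r(x)e^{1-r(x)}=\frac xM.
\end{equation}
The function $q$ is decreasing with $q(M/y)=1$, and $r$ is increasing with $r(M)=1$.

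Suppose that $a=jd\le M$, where $j,d\in\mathbb N$. Then $j/y=q(d)r(a)e^{q(d)-r(a)}$, so \eqref{eW} and Lemma \ref{lE}(ii) give $(1+r(a))W(j)\ge1-q(d)$. Since $W$ is nonnegative and completely multiplicative, it follows that
\begin{equation}\label{eDual}
(1-q(d))_+W(d)\le(1+r(a))W(a).
\end{equation}
Let
$$F(x)=\begin{cases}(1-q(x))_+&\text{if }0<x\le n,\\ -(1+r(x))&\text{if }m<x\le M,\\ 0&\text{otherwise.}\end{cases}$$
Every $d\in[n]$ with $W(d)>0$ is $2L$-smooth, and hence is matched. Summing \eqref{eDual} over the matched pairs, we obtain $\sum_aF(a)W(a)\le0$. The function $F$ vanishes outside $[M/y,M]$, and its positive and negative parts have total variation at most $2$ and $4$, respectively. Lemma \ref{lD} therefore yields
\begin{equation}\label{eI}
\int_0^\infty F(x)\,\frac{dx}{x}\le O(\eps).
\end{equation}

It remains to compute this integral. For $t>0$ let $\Phi(t)=\int_t^\infty(1-u^2)_+\,du/u$. For $t\le1$ we have $\Phi(t)=\ln\frac1t-\frac12+\frac{t^2}{2}$, and so $\Phi(t)\ge\ln\frac1t-\frac12$ for all $t>0$. By \eqref{eqr},
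$$\frac{dx}{x}=-\frac{1+q}{q}\,dq\qquad\text{and}\qquad\frac{dx}{x}=\frac{1-r}{r}\,dr.$$
Writing $q_*=q(n)$ and $r_*=r(m)$, we get
$$\int_0^\infty F(x)\,\frac{dx}{x}=\Phi(q_*)-\Phi(r_*)\ge\ln\frac{r_*}{q_*}-\frac{r_*^2}{2}.$$
Equations \eqref{eqr} also give $\ln(r_*/q_*)=\ln(mny/M^2)-2+q_*+r_*$. As $r_*\le1$, the integral is at least $\ln(mny/M^2)-2$. By \eqref{eI} we conclude that $M\ge e^{-1-O(\eps)}\sqrt{mny}$, which is the required bound.
\end{proof}

\subsection{The upper bound in Theorem \ref{t1}}

\begin{proposition}\label{pU}
If $n\le m\le2nL$, then
$$g(n,m)\le\left(\frac1e+O\Big(\eps\ln\frac1\eps\Big)\right)\sqrt{2mnL}+O(m).$$
\end{proposition}

The proof takes four steps. Put $\rho=\sqrt{m/(2nL)}$, so that $\rho\le1$ and $\rho\sqrt{2mnL}=m$.

\medskip\noindent
{\bf Step 1: a common multiplier for the large differences.}
\smallskip

\noindent
Let
$$J=\left\lceil\max\left\{\frac mn,\ \eps\sqrt{\frac{2mL}{n}}\right\}\right\rceil,\qquad X=\frac mJ,\qquad z=\frac{J^2n}{m},\qquad r_0=\sqrt{\frac{z}{2L}}.$$
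Then $X\le n$ and $zX=Jn\ge m$. The maximum above is at least $1$, so rounding it up at most doubles it. Hence
\begin{equation}\label{er0}
\max\{\rho,\eps\}\le r_0\le2\max\{\rho,\eps\},\qquad \frac{Jn}{r_0}=\sqrt{2mnL}.
\end{equation}
For $X<d\le n$ we take $a_d=Jd$. These numbers are distinct and lie in $(m,Jn]$. The remaining differences $d\le X$ will be matched to integers larger than $Jn$.

\medskip\noindent
{\bf Step 2: blocks of primes and their subintervals.}
\smallskip

\noindent
Put $\delta=\eps^2$ and $z_i=ze^{i\delta}$. For every $i\ge1$, let $P_i$ be the set of primes in $(z_{i-1},z_i]$, and let $N_i=|P_i|$. Since $z\ge2\eps^2L\ge\sqrt L$, it follows from \eqref{eP} that
$$N_i\ln z_i\ge\vartheta(z_i)-\vartheta(z_{i-1})\ge(1-e^{-\delta}-2\delta^2)z_i\ge(1-3\delta)\delta z_i.$$
Using also $\ln z_{i-1}\ge(1-\delta)\ln z_i$ and $\eps\ge L^{-1/20}$, we obtain, for all $i\ge1$,
\begin{equation}\label{eN}
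\frac{\delta z_i}{N_i}\le(1+\eps)\ln z_{i-1}\qquad\text{and}\qquad N_i\ge\frac2\eps.
\end{equation}

For a positive integer $a$, let $\Omega_i(a)=\sum_{p\in P_i}v_p(a)$ and define
$$\beta_i(a)=(1+5\eps)\,\delta\,\frac{\Omega_i(a)}{N_i+2\Omega_i(a)},\qquad\alpha_i(a)=\delta-\beta_i(a).$$
Then $0\le\beta_i(a)\le2\delta/3$ and
\begin{equation}\label{eA}
\frac\delta3\le\alpha_i(a)\le\delta\,\frac{N_i+\Omega_i(a)}{N_i+2\Omega_i(a)}\le\delta.
\end{equation}
Let $A_i(a)=\sum_{j=1}^i\alpha_j(a)$ and $B_i(a)=\sum_{j=1}^i\beta_j(a)$, so that $A_i(a)+B_i(a)=i\delta$ for all $i\ge0$. Finally, let $B(a)=\sum_{j\ge1}\beta_j(a)$. This sum has only finitely many nonzero terms.

Informally, on the logarithmic scale the block $P_i$ carries a subinterval of length $\alpha_i$ to a subinterval of length $\beta_i$. The former subintervals are laid out downwards from $X$, and the latter upwards from $Jn$.

To make this precise, we choose a random multiple of each $d\le X$ as follows. Pick $\tau$ uniformly from $[\eps,2\eps]$, and let $i\ge1$ be the index for which
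\begin{equation}\label{eChoice}
A_{i-1}(d)<\ln\frac Xd+\tau\le A_i(d).
\end{equation}
By \eqref{eA}, there is exactly one such index. Next, pick $p\in P_i$ with probability
$$\frac{v_p(d)+1}{N_i+\Omega_i(d)},$$
as in P\'olya's urn. Let $\mu_d$ be the distribution of the resulting multiple $a=dp$.

We now locate this multiple. Write $s(a)=\ln\frac{a}{Jn}$. Since $Jn=zX$, we have
$$s(a)-\tau-B_{i-1}(d)=\left(\ln\frac pz-(i-1)\delta\right)-\left(\ln\frac Xd+\tau-A_{i-1}(d)\right).$$
Both expressions in large parentheses lie in $(0,\delta]$, and thus
\begin{equation}\label{eLoc}
|s(a)-\tau-B_{i-1}(d)|<\delta.
\end{equation}
In particular, $0<s(a)<B(d)+3\eps$. In other words,
\begin{equation}\label{eSupp}
\mu_d\text{ is supported on the interval }\big(Jn,\ Jn\,e^{B(d)+3\eps}\big].
\end{equation}

\medskip\noindent
{\bf Step 3: no integer is overloaded.}
\smallskip

\noindent
We show that $\sum_{d\le X}\mu_d(a)\le1$ for every positive integer $a$. Only differences of the form $d=a/p$, with $p\in P_i$ for some $i$, can contribute. For such a difference we have $v_p(d)+1=v_p(a)$, $\Omega_i(d)=\Omega_i(a)-1$, and $\Omega_j(d)=\Omega_j(a)$ for all $j\ne i$. In particular,
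\begin{equation}\label{eSame}
B_{i-1}(d)=B_{i-1}(a).
\end{equation}
The event \eqref{eChoice} has probability at most $\alpha_i(d)/\eps$. Hence, by \eqref{eA} and the bound $N_i\ge2/\eps$,
$$\mu_d(a)\le\frac{\alpha_i(d)}{\eps}\cdot\frac{v_p(a)}{N_i+\Omega_i(d)}\le\frac\delta\eps\cdot\frac{v_p(a)}{N_i+2\Omega_i(a)-2}\le\frac{(1+\eps)\delta}{\eps}\cdot\frac{v_p(a)}{N_i+2\Omega_i(a)}.$$
Summing over the primes $p\in P_i$ that divide $a$, we see that the block $P_i$ contributes at most
$$\frac{1+\eps}{1+5\eps}\cdot\frac{\beta_i(a)}{\eps}.$$

By \eqref{eLoc} and \eqref{eSame}, this block contributes nothing unless
$$s(a)-2\eps-\delta<B_{i-1}(a)<s(a)-\eps+\delta.$$
For the indices $i$ satisfying this condition, the intervals $[B_{i-1}(a),B_i(a))$ are pairwise disjoint and have lengths $\beta_i(a)\le\delta$. They all lie in one interval of length $\eps+3\delta$, which therefore bounds the sum of their lengths. Consequently,
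$$\sum_{d\le X}\mu_d(a)\le\frac{1+\eps}{1+5\eps}\cdot\frac{\eps+3\delta}{\eps}=\frac{(1+\eps)(1+3\eps)}{1+5\eps}\le1.$$
Combining Lemma \ref{lH} with \eqref{eSupp} and Step 1, we arrive at
\begin{equation}\label{eg}
g(n,m)\le Jn\,\exp\Big(3\eps+\max_{d\le n}B(d)\Big).
\end{equation}

\medskip\noindent
{\bf Step 4: the total length of the subintervals.}
\smallskip

\noindent
Fix $d\le n$ and put $r_i=\sqrt{z_i/(2L)}=r_0e^{i\delta/2}$. Applying Lemma \ref{lE}(iii) with $v=\Omega_i(d)/N_i$ and $r=r_i$, we get
$$\frac{B(d)}{1+5\eps}\le\frac1{2L}\sum_{i\ge1}\frac{\delta z_i}{N_i}\,\Omega_i(d)+\frac\delta2\sum_{i\ge1}(1-r_i)_+^2.$$
By \eqref{eN}, the first term on the right is at most
$$\frac{1+\eps}{2L}\sum_{i\ge1}\Omega_i(d)\ln z_{i-1}\le\frac{1+\eps}{2L}\,\ln d\le\frac{1+\eps}{2}.$$
Since $\ln(r_i/r_{i-1})=\delta/2$, the second term is at most
$$\int_{r_0}^\infty(1-r)_+^2\,\frac{dr}{r}\le\ln\frac1{r_0}-\frac32+2r_0.$$
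Indeed, for $r_0\le1$ the integral equals the right-hand side minus $r_0^2/2$, while for $r_0>1$ the integral vanishes and the right-hand side is positive. In view of \eqref{er0}, it follows that
$$B(d)\le\ln\frac1{r_0}-1+O\Big(\rho+\eps\ln\frac1\eps\Big).$$
Substituting this into \eqref{eg} and using \eqref{er0} once more, we obtain
$$g(n,m)\le\left(\frac1e+O\Big(\rho+\eps\ln\frac1\eps\Big)\right)\sqrt{2mnL}.$$
As $\rho\sqrt{2mnL}=m$, Proposition \ref{pU} is proved. \hfill$\Box$

\medskip
For $m=n$, Propositions \ref{pL} and \ref{pU} give
\begin{equation}\label{eFinal}
f(n)=g(n,n)-n=\left(\frac{\sqrt2}{e}+O\Big(\eps\ln\frac1\eps\Big)\right)n\sqrt L,
\end{equation}
where the term $O(n)$ has been absorbed using $\eps\ge L^{-1/20}$. Theorem \ref{t1} follows, with $c=c_0/20$. \hfill$\Box$

\section{Bounds for $f(n,m)$ when $m\le n\ln n$; Proof of Theorem \ref{t2}}\label{s3}

For $n\le m\le nL$, Theorem \ref{t2} is immediate from Propositions \ref{pL} and \ref{pU}. Smaller values of $m$ are handled by a simple symmetry, for which we claim no novelty.

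\begin{lemma}\label{lS}
For all positive integers $m$ and $n$ we have $g(n,m)=g(m,n)$.
\end{lemma}
\begin{proof}
We may assume that $m<n$. A matching of $[m]$ into $(n,M]$ extends to a matching of $[n]$ into $(m,M]$ by taking $a_d=d$ for $m<d\le n$.

Conversely, let $\varphi:[n]\to(m,M]$ be an injection with $d\mid\varphi(d)$ for all $d$. Starting from $d\in[m]$, form the sequence $d,\varphi(d),\varphi(\varphi(d)),\ldots$, and stop at the first term larger than $n$. Since $\varphi$ is injective and takes no value in $[m]$, no term is repeated, and sequences with different starting points are disjoint. So each sequence terminates, and the last terms form a matching of $[m]$ into $(n,M]$.
\end{proof}

Suppose that $n/L\le m<n$. Then $\ln m=L+O(\ln L)$, and hence $m<n\le2m\ln m$. We may thus apply Propositions \ref{pL} and \ref{pU} with the roles of $m$ and $n$ exchanged. By Lemma \ref{lS}, and again with $c=c_0/20$,
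$$g(n,m)=g(m,n)=\left(\frac{\sqrt2}{e}+O\!\left(e^{-c\sqrt{\ln L}}\right)\right)\sqrt{mnL}+O(n),$$
as needed.

Finally, suppose that $m<n/L$. The function $g(n,m)$ is nondecreasing in $m$, so the previous case gives $f(n,m)\le g(n,\lceil n/L\rceil)=O(n)$. Since also $\sqrt{mnL}<n$, the asserted formula holds in this range too. \hfill$\Box$

\section{Concluding remarks and open problems}\label{s4}

\subsection{Why the two bounds meet}
For $r\le1$, equality holds in Lemma \ref{lE}(iii) exactly when $v=(1-r)/(2r)$. So the differences that need the most room in Step 4 are those in which the primes near $p\le2\ln n$ have average exponent about
$$\frac12\left(\sqrt{\frac{2\ln n}{p}}-1\right).$$
For large $p$ this is essentially the expected exponent of $p$ in the random integer $\mathbf b$ from Lemma \ref{lD}. In the language of linear programming, the distributions $\mu_d$ form a fractional matching, and the weights in \eqref{eDual} form a dual certificate showing that it is asymptotically optimal.

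\subsection{The error term}
The choice of $\eps$ was limited only by \eqref{eP}, so better information on primes gives a better error term. We have not tried to optimize the exponent below.

\begin{proposition}
If the Riemann Hypothesis holds, then
$$f(n)=\left(\frac{\sqrt2}{e}+O\big((\ln n)^{-1/21}\big)\right)n\sqrt{\ln n}.$$
\end{proposition}
\begin{proof}
Under this hypothesis $\vartheta(x)=x+O(\sqrt x(\ln x)^2)$, see \cite[Theorem 13.1]{MV}. Hence \eqref{eP}, and with it \eqref{eFinal}, holds for $\eps=L^{-1/20}$.
\end{proof}

\subsection{A conjecture}
Theorem \ref{t2} stops being an asymptotic formula when $m$ has order $n\ln n$, which is the range studied by Kominers \cite{Ko}. There all available multipliers have order at least $\ln n$, and we expect composite multipliers to affect the constant.

\begin{conjecture}
For every fixed $\lambda>0$, the ratio $f(n,\lfloor\lambda n\ln n\rfloor)/(n\ln n)$ tends to a limit $\gamma(\lambda)$ as $n\to\infty$.
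\end{conjecture}

By Theorem \ref{t2}, such a limit must satisfy $\gamma(\lambda)=\sqrt{2\lambda}/e+O(\lambda)$ as $\lambda\to0$. Our arguments do not address the separate conjecture of Erd\H{o}s and Pomerance that $\max_mf(n,m)=n^{1+o(1)}$.

\end{document}
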